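\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\newtheorem{pr}[tm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\newtheorem{re}[tm]{Remark}
\newtheorem{exm}[tm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\m}{\mathsf m}
\newcommand{\1}{\mathbf 1}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\allowdisplaybreaks
\begin{document}

\title{Hydrodynamic limit of non-gradient lattice gases\\
on weighted Riemannian manifolds:\\
attractive interactions on surfaces at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
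\maketitle

\begin{abstract}
We consider a lattice gas with killing on a bounded-degree discretization of a
geodesically and stochastically complete weighted Riemannian manifold. The
particles have a finite-range interaction and site energies, and no gradient or
equi-partition condition is imposed. On surfaces, we prove that for every
attractive interaction, at every temperature and for arbitrary bounded disorder,
the empirical density converges, with exponentially small error probability, to
the unique bounded weak solution of $\partial_tu=\Delta_\mu\Phi(u)-Vu$. The
function $\Phi$ is given by a Green--Kubo formula and does not depend on the
surface. The same holds in every dimension for weak interactions of either
sign. The proof rests on a local form of the non-gradient method, which needs
mixing only at almost every chemical potential, and on the fact that planar
attractive systems always have this much mixing. No curvature bound is used.
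\end{abstract}

\section{Introduction}

A {\it hydrodynamic limit} identifies the deterministic equation obeyed by the
conserved density of a large stochastic particle system. Its purpose is to
derive the laws of transport, together with their coefficients, from the
microscopic interaction. See \cite{Spo91,KL99} for general accounts.

The basic model of diffusive transport is the {\it lattice gas}, in which
particles jump between nearby sites, subject to exclusion, with rates
reversible for a Gibbs measure. Except in special cases its current is not a
discrete gradient. The method for such {\it non-gradient} systems is due to
Varadhan \cite{Var93} and Quastel \cite{Qua92}. On $\Z^d$ it has been carried
out for Bernoulli measures \cite{FUY96,FGW24}, for product measures with site
disorder \cite{FM03,Qua06}, and by Varadhan and Yau \cite{VY97} for
translation-invariant Gibbs measures under strong mixing conditions at all
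chemical potentials. These conditions exclude phase transitions. They are also
unsuitable for disordered systems at low temperature, which contain arbitrarily
large slowly relaxing regions \cite{CMM97}. Rezakhanlou \cite{Rez90} allowed
phase transitions in a gradient model.

On Riemannian manifolds much less is known. Van Ginkel and Redig \cite{GR20}
treated the symmetric exclusion process on closed manifolds, and Junn\'e, Redig
and Versendaal \cite{JRV24} treated complete ones. Ishiwata, Kawabi and Tsunoda
\cite{IKT26}, building on \cite{IK24}, included killing and removed the
curvature assumptions. In these works exclusion is the only interaction, the
degree of the graph diverges, and the limit equation is linear. Moreover,
\cite{IKT26} requires neighboring cells to have almost equal measure, so that
the nonlinear part of the current cancels. For a nonlinear limit on a fractal,
see \cite{vMT26}.

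In this paper we ask which equation a lattice gas with a fixed microscopic
range of jumps and of interaction obeys on a manifold. Since a manifold carries
no periodic lattice, we use an isotropic net, for instance a random one. The
irregularity of the net acts as quenched disorder. Thus the difficulties of
\cite{Qua06} and \cite{VY97} occur together, in infinite volume and without
translation invariance.

Our main result (Theorem \ref{main}) is that the density converges to the
solution of
\[
\partial_tu=\Delta_\mu\Phi(u)-Vu .
\]
The geometry enters only through the weighted Laplacian, and the microscopic
model only through $\Phi$. On surfaces this holds for all attractive pair
interactions and all bounded site energies, {\it with no assumption on the
temperature, on mixing, or on the absence of phase transitions}. In higher
dimensions it holds for weak interactions, and more generally under the
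criterion of Theorem \ref{crit}. We do not settle the low-temperature problem
for $d\ge3$.

The proof has three main ingredients. First, a local entropy inequality, built
from a random soft cutoff, holds for every interaction. It shows that the
macroscopic current vanishes almost everywhere on each set where the chemical
potential has zero gradient. Hence any Lebesgue null set of chemical potentials
may be ignored, including all critical and coexistence points. Second, we prove
Varadhan's decomposition of closed forms from a Poincar\'e inequality for spin
flips with random unbounded weights. No spectral gap for the conservative
dynamics and no equivalence of ensembles is used. Third, for planar attractive
systems this inequality holds at almost every chemical potential.

Several ideas come from earlier work. Entropy production estimates originate in
\cite{GPV88}, and their localization in \cite{Fri90}. Convergence of the
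specific entropy is studied in \cite{Kos01}. The long-jump currents and Lemma
\ref{move} are modelled on \cite{Qua06}, and the limit in Section \ref{two} is a
two-scale limit in the spirit of \cite{ZP06}. Section \ref{plane} uses the
two-replica representation of \cite{CMR98}, a finite-size criterion as in
\cite{AP19}, the planar boundary argument of \cite{MOS94}, and the bisection
method of \cite{BCC02}. For the Gaussian random field Ising model on $\Z^2$,
exponential decay of correlations is proved in \cite{DX21,AHP20}. Our argument
uses no property of the law of the field, and gives the decay for almost every
chemical potential only.

The paper is organized as follows. Section 2 contains the model and the main
results. In Section 3 we prove the hydrodynamic limit under a Poincar\'e
inequality at almost every chemical potential. Section 4 establishes this
inequality, and Section 5 proves uniqueness for the limit equation.

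\medskip\noindent{\bf Notation.}
\begin{itemize}
\item $c$ and $C$ are positive constants which may change from line to line.
\item On $\Z^d$, $|x|$ is the maximum norm, $\La_L=\{|x|\le L\}$, and $\tau_x$
is the shift.
\item For a configuration $\eta$, the configuration $\eta^{xy}$ has the spins at
$x,y$ exchanged, while $\eta\cup x$ and $\eta\setminus x$ have the spin at $x$
set to $1$ and $0$. We put $\nabla_{xy}f=f(\eta^{xy})-f(\eta)$ and
$\partial_xf=f(\eta\cup x)-f(\eta\setminus x)$.
\item $\nu[f]$ is the integral of $f$ with respect to $\nu$, and
$q(\la)=e^\la/(1+e^\la)$ for $\la\in[-\infty,\infty]$.
\end{itemize}

\section{Model and main results}

\subsection{Weighted Riemannian manifold}

Let $(M,g)$ be a connected, geodesically complete Riemannian manifold of
dimension $d\ge2$. Let $\mu=w\,{\rm vol}_g$ with $w$ smooth and positive, and
let $\Delta_\mu=w^{-1}{\rm div}(w\nabla)$. We call $M$ {\it stochastically
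complete} if the minimal heat semigroup of $\Delta_\mu$ preserves constants
\cite{Gri09}. We fix a smooth killing potential $V\ge0$. For $\e>0$, distances
at the microscopic scale are measured by
\[
r_\e(x,y)=\e^{-1}\big(w(x)w(y)\big)^{1/(2d)}d(x,y).
\]

\subsection{Graph discretization by marked nets}

A {\it marked net} is a locally finite set of points with site energies $h_x$,
symmetric couplings $J_{xy}$ and symmetric conductances $a_{xy}\ge0$. We require
that each $x$ has finitely many $y$ with $(J_{xy},a_{xy})\neq(0,0)$. Marked nets
in $\R^d$ carry the topology of local convergence of points and marks.

Let $\mathbb X_\e$ be marked nets in $M$, indexed by a sequence $\e\searrow0$.
Given an orthonormal frame at $z$, let $\omega^\e_z$ be the image of
$\mathbb X_\e\cap B(z,\sqrt\e)$ in $\R^d$ under
$\e^{-1}w(z)^{1/d}\exp_z^{-1}$. We assume the following.
\begin{description}
\item[(A):] There is $R$ such that, on each compact set and for small $\e$,
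distinct points of $\mathbb X_\e$ satisfy $r_\e\ge1$, and each point of $M$ is
within $r_\e$-distance $3$ of $\mathbb X_\e$. Moreover $|h|,|J|,a\le R$,
$J_{xy}=a_{xy}=0$ if $r_\e(x,y)>R$, and $a_{xy}\ge1/R$ if $r_\e(x,y)\le7$.
\item[(B):] There is a law $Q$ on marked nets in $\R^d$, invariant under
Euclidean motions and mixing under translations, such that
\[
\lim_{\e\searrow0}\int\varphi(z)F(\omega^\e_z)\,\mu(dz)=Q[F]\int\varphi\,d\mu
\]
for every smooth local orthonormal frame, every continuous $\varphi$ compactly
supported in its domain, and every bounded continuous $F$.
\end{description}
We write $\iota$ for the intensity of $Q$. On surfaces we also use:
\begin{description}
\item[(C):] $Q$ is the law of a translation-equivariant function of a marked
Poisson process. The radius of the smallest centered ball in which the Poisson
process determines the points of the unit ball and their marks has finite
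moments of all orders.
\end{description}
Example \ref{net} constructs such nets on every $M$.

\subsection{Lattice gas on the net}

For $\eta\in\{0,1\}^{\mathbb X_\e}$, consider the formal Hamiltonian
\[
H(\eta)=-\sum_{\{x,y\}}J_{xy}\eta_x\eta_y-\sum_xh_x\eta_x .
\]
The inverse temperature is absorbed in $J$ and $h$. The interaction is {\it
attractive} if $J\ge0$. Fix a continuous $\psi>0$ with
$\psi(s)=e^{-s}\psi(-s)$, for example $\psi(s)=1\wedge e^{-s}$, and put
$c_{xy}=a_{xy}\psi(\nabla_{xy}H)$. On local functions, define
\[
\mathcal L_\e f=\e^{-2}\sum_{\{x,y\}}\big(w(x)w(y)\big)^{1/d}c_{xy}\nabla_{xy}f
-\sum_xV(x)\eta_x\partial_xf .
\]
Let $(\eta(t))_{0\le t\le T}$, with law $\mathbb P_\e$, be any solution of the
martingale problem for $\mathcal L_\e$ with a deterministic initial
configuration. A solution exists by the positive maximum principle, as in
\cite[Section 3.2]{IKT26}. The empirical measure is
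\[
\pi^\e_t=\iota^{-1}\e^d\sum_{x\in\mathbb X_\e}\eta_x(t)\delta_x .
\]

\subsection{Hydrodynamic equation}

For a net in $\R^d$ and a cube $B$, let $Z_B(\la)$ be the partition function of
$H-\la\sum\eta_x$ in $B$ with empty boundary condition. The pressure
\[
p(\la)=\lim_{B\nearrow\R^d}(\iota|B|)^{-1}Q[\log Z_B(\la)]
\]
exists, because $\log Z$ is additive up to surface terms. Conditioning on the
spins outside a maximal non-interacting set shows that the particle number has
variance at least $cq(1-q)|B|$. Hence $p''\ge cq(1-q)$ in the sense of
distributions. For $u\in(0,1)$ let $\la(u)$ be the unique $\la$ with
$u\in\partial p(\la)$, and put $\la(0)=-\infty$, $\la(1)=\infty$. Then
$u\mapsto q(\la(u))$ is Lipschitz and non-decreasing.

Suppose that the Gibbs measure at chemical potential $\la$ is unique for
$Q$-almost every net $\omega$. Under the assumptions of Theorem \ref{main}, this
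will be shown for almost every $\la$. Let $P_\la$ be the joint law of
$(\omega,\eta)$. The conductivity is given by the Green--Kubo variational formula
\begin{equation}\label{sigma}
\sigma(\la)=\frac1{4\iota}\inf_FP_\la\Big[\sum_{x\in\omega\cap[0,1)^d}
\sum_{y\in\omega}c_{xy}\big((y^1-x^1)(\eta_x-\eta_y)+\nabla_{xy}\Gamma_F\big)^2\Big].
\end{equation}
Here $F(\omega,\eta)$ is bounded, measurable and local, and
$\Gamma_F=\int_{\R^d}\tau_zF\,dz$. We have
\begin{equation}\label{sigmab}
cq(1-q)\le\sigma\le Cq(1-q).
\end{equation}
The upper bound follows by taking $F=0$, and the lower bound is proved at the
end of Section \ref{closed}. Define
\[
\Phi(u)=\int_{-\infty}^{\la(u)}\sigma(s)\,ds,\qquad 0\le u\le1 .
\]
This function is Lipschitz and non-decreasing, and depends only on $Q$ and
$\psi$. Its intervals of constancy are the phase coexistence intervals, that is,
the non-trivial intervals $\partial p(\la)$. The hydrodynamic equation is
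\begin{equation}\label{pde}
\partial_tu=\Delta_\mu\Phi(u)-Vu,\qquad u(0,\cdot)=u_0 .
\end{equation}

\begin{df}
A measurable $u:[0,T]\times M\to[0,1]$ is a {\it bounded weak solution} of
\eqref{pde} if, for all $t\le T$ and $\varphi\in C_c^\infty(M)$,
\[
\int(u_t-u_0)\varphi\,d\mu
=\int_0^t\!\!\int\big(\Phi(u_s)\Delta_\mu\varphi-Vu_s\varphi\big)\,d\mu\,ds .
\]
\end{df}

\begin{tm}\label{uniq}
If $M$ is stochastically complete and $\Phi$ is Lipschitz and non-decreasing,
then \eqref{pde} has at most one bounded weak solution.
\end{tm}

\subsection{Main results}

\begin{tm}\label{main}
Let $M$ be stochastically complete, and assume {\bf(A)}, {\bf(B)} and one of
the following:
\begin{enumerate}
\item[\rm(i)] $d=2$, $J\ge0$, and {\bf(C)} holds;
\item[\rm(ii)] $d\ge2$, and $\sum_y|J_{xy}|\le J_0$ for all $x$, $Q$-almost
surely, for some $J_0<4$.
\end{enumerate}
Suppose that $\pi^\e_0\to u_0\mu$ vaguely. Then \eqref{pde} has a unique bounded
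weak solution $u$. For all $\varphi\in C_c^\infty(M)$ and $\delta>0$ there is
$c>0$ such that, for small $\e$,
\begin{equation}\label{claim}
\mathbb P_\e\Big(\sup_{t\le T}\Big|\lan\pi^\e_t,\varphi\ran
-\int u_t\varphi\,d\mu\Big|>\delta\Big)\le\exp(-c\e^{-d}).
\end{equation}
\end{tm}

Passing to almost surely convergent subsequences gives the following.

\begin{co}
Suppose that the nets and the initial configurations are random, that {\bf(A)}
holds surely, and that the limits in {\bf(B)} and $\pi_0^\e\to u_0\mu$ hold in
probability. Under the other assumptions of Theorem \ref{main}, the supremum in
\eqref{claim} tends to zero in probability.
\end{co}

\begin{exm}[Random sequential nets]\label{net}
Let $M_\e\nearrow M$ be relatively compact open sets. Take a Poisson process of
intensity $\e^{-d}\mu(dx)\,dt$ on $M_\e\times(0,\infty)$. Give each point an
independent uniform threshold $v\in[1/2,1]$ and an independent uniform priority.
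Call $(x,t)$ a candidate if some $y\in M_\e$ with $r_\e(x,y)<1$ is at
$r_\e$-distance more than $v$ from all earlier points. Go through the finitely
many candidates in order of priority, and keep each one that is at distance at
least $1$ from those already kept. The earliest point in any unit ball is a
candidate, so the resulting net has the separation and density required in
{\bf(A)}. We may take i.i.d.\ bounded $h_x$, and take $J_{xy}$ and $a_{xy}$ to
be continuous compactly supported functions of $r_\e(x,y)$, with $a>0$ on
$[0,7]$.

The same rule defines a law $Q$ on $\R^d$. There the candidates have a finite
range of dependence, and their number in a unit cube has exponential tails. The
fate of a candidate depends only on chains of nearby candidates with monotone
priorities. After erasing loops, a chain of diameter $n$ visits $cn$ distinct
unit cubes, so such a chain starts near the origin with probability at most
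$C^n/\lfloor cn\rfloor!$. This gives {\bf(C)}, and hence mixing.

Almost surely, the net in a bounded set is determined by finitely many strict
inequalities. It is therefore stable under small perturbations of the metric.
Thus, for $z\ne z'$, the pair $(\omega^\e_z,\omega^\e_{z'})$ converges in law to
$Q\otimes Q$. Computing the mean and the variance gives {\bf(B)} in probability.
The marks may equally be any bounded local functions of the net and of i.i.d.\
labels which satisfy {\bf(A)}, are isometry-equivariant and are almost surely
continuous.
\end{exm}

\begin{re}
(i) Let $w\equiv1$ and consider the Voronoi cells of this net. The jump rates
$\mu(Y)/\mu(\mathcal N(X))$ of \cite{IKT26}, where $\mathcal N(X)$ is the union
of the neighbors of $X$, correspond to $J=0$, $\psi(s)=e^{-s/2}$ and
$e^{h_X}=\e^{-2d}\mu(X)\mu(\mathcal N(X))$. Case (ii) covers them when the
proximity radius is a generic large fixed multiple of $\e$. No equi-partition
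condition is needed.

(ii) Isotropy is used only to make $\sigma$ a scalar, and Sections 3 and 4 are
written on $\Z^d$. The proof therefore also applies to the Kawasaki dynamics of
the ferromagnetic Ising model on $\Z^2$ in any bounded i.i.d.\ field, at every
temperature.
\end{re}

\section{Proof of Theorem \ref{main}}

We first transfer the problem to $\Z^d$ in a chart. We then prove a local
entropy inequality, and use it to construct a closed form which describes the
deviation from local equilibrium. At regular chemical potentials we identify
this form and obtain Fick's law. A second use of the entropy inequality disposes
of the remaining chemical potentials.

\subsection{Preliminary computations}\label{prelim}

Each point has a relatively compact chart onto a cube $D$ in which
$\mu=\kappa_0\,dz$, with $\kappa_0$ as small as we wish. To obtain it, integrate
the density of $\mu$ in the first coordinate and dilate. We choose $\kappa_0$ so
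that each cell $\e(x+[0,1)^d)$ contains at most one point of the net, and label
that point by $x\in\Z^d$. Such an $x$ is called a {\it site}. We absorb
$(w(x)w(y))^{1/d}$ in $a_{xy}$.

After enlarging $R$, the labelled net $\omega^\e$ has the following properties.
The marks are bounded by $R$ and have range $R$. Every translate of $\La_R$
contains a site. Any two sites $x,y$ are joined, within distance $R$ of the
segment between them, by a path of at most $R|x-y|$ steps with $a\ge1/R$. The
labelled nets with these properties form a compact space. A {\it bond} is a
pair $b=\{x,y\}$ with $a_{xy}>0$. Spins vanish off the sites.

Let $Q_z$ be the law obtained from $Q$ by the linear change from the rescaled
frame at $z$ to chart coordinates, multiplication of $a$ by $w(z)^{2/d}$, and
labelling. For continuous local $F$ and $\varphi\in C_c(D)$,
\begin{equation}\label{erg}
\e^d\sum_x\varphi(\e x)F(\tau_x\omega^\e)\longrightarrow\int\varphi(z)Q_z[F]\,dz .
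\end{equation}
Indeed, before labelling, any limit of these averages is described by
$\Z^d$-stationary laws. By {\bf(B)}, their averages over shifts in $[0,1)^d$ are
the linear images of $Q$. These are $\Z^d$-ergodic, hence extremal, so the
averaging can be omitted. Finally, labelling is almost surely continuous.

The density of sites under $Q_z$ is $\bar\rho=\kappa_0\iota$, and the pressure
per cell is $\mathsf p=\bar\rho p$. We write $\rho=\bar\rho u$.

\begin{df}
We call $\la\in\R$ {\it regular} for $Q_z$ if the Gibbs measure at $\la$ is
almost surely unique, and there are weights $\mathsf w^L_x(\omega)\ge0$ with
$\sup_{L,x}Q_z[(\mathsf w_x^L)^{2d}]<\infty$ such that
\begin{equation}\label{poin}
\Var_\m(f)\le\sum_{x\in\La_L}\mathsf w^L_x\,\m[(\partial_xf)^2]
\end{equation}
for all $f$ and every Gibbs measure $\m$ on $\La_L$ at $\la$, with arbitrary
boundary condition.
\end{df}

\begin{tm}\label{crit}
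Let $M$ be stochastically complete and assume {\bf(A)} and {\bf(B)}. If
Lebesgue-almost every $\la$ is regular for all the laws $Q_z$, then the
conclusion of Theorem \ref{main} holds.
\end{tm}

The rest of this section proves Theorem \ref{crit}. For sites $x\neq y$ put
\[
E_x=h_x+\sum_yJ_{xy}\eta_y,\quad\alpha_x=\eta_xe^{-E_x},\quad\beta_x=1-\eta_x,
\quad W_{xy}=\alpha_x\beta_y-\beta_x\alpha_y ,
\]
and let $\alpha=\beta=0$ off the sites. A {\it Gibbs state} at
$\la\in[-\infty,\infty]$ is a stationary law $P$ of $(\omega,\eta)$, with first
marginal $Q_z$, such that
\begin{equation}\label{gnz}
(1-q)P[G\alpha_0]=qP[G\beta_0]\quad\text{for all bounded $G$ not depending on }\eta_0 .
\end{equation}
This says that the conditional law $P^\omega$ of $\eta$ is a Gibbs measure. In
particular $P[\alpha_x\beta_y]\le Cq(1-q)$.

For finite $\la$, changing the boundary condition alters $\log Z$ by a surface
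term. Jensen's inequality, applied to $\exp(s\sum_{\La_L}\eta_x)$, therefore gives
$sP[\eta_0]\le\mathsf p(\la+s)-\mathsf p(\la)$. Hence
\begin{equation}\label{state}
\la=\la\big(P[\eta_0]/\bar\rho\big),
\end{equation}
which is also clear for $\la=\pm\infty$. If the Gibbs measure is almost surely
unique, then $P$ is ergodic. Indeed, spatial averages of local functions have
limits which are tail measurable in $\eta$. These limits are thus invariant
functions of $\omega$ alone.

Let $\m$ be a Gibbs measure with constant chemical potential, let $\nu=f\m$, and
let $G$ not depend on $\eta_x,\eta_y$. Then
$\nu[GW_{xy}]=-\m[G\alpha_x\beta_y\nabla_{xy}f]$, and so
\begin{equation}\label{ibp}
|\nu[GW_{xy}]|\le C\,\nu[G^2\1_{\eta_x\ne\eta_y}]^{1/2}\,
\m[(\nabla_{xy}\sqrt f)^2]^{1/2}.
\end{equation}
By detailed balance, $c_{xy}A$ is of the form $GW_{xy}$ whenever
$A(\eta^{xy})=-A(\eta)$.

We shall use auxiliary random marks. Choose $\kappa$ so that
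$\theta_x:=\kappa(\alpha_x+\beta_x)\in[c,1/2]$ at all sites. Given a set of
mutually non-interacting sites, declare each of them {\it free} with probability
$\theta_x(\eta)$, independently given $\eta$. Since
$e^{E_x\eta_x}\theta_x=\kappa$, we obtain:
\begin{quote}
(F) Under a Gibbs measure, given the free set and all the other spins, the spins
at the free sites are independent Bernoulli variables of mean $q$.
\end{quote}
Let $T_{xy}$ be the set of sites within a large fixed distance of the segment
from $x$ to $y$.

\begin{lm}\label{move}
Let $\m$ be a Gibbs measure with constant chemical potential on a set containing
$T_{xy}$, and let $\Psi$ be convex and non-decreasing with $\Psi(0)=0$. For
every $f$,
\begin{align}
\m[(\nabla_{xy}f)^2]&\le C|x-y|^4\sum_{b\subset T_{xy}}\m[c_b(\nabla_bf)^2],
\label{mv1}\\
\m\Big[\Psi\Big(\frac{|\nabla_{xy}f|}{C|x-y|}\Big)\Big]&\le\frac C{|x-y|}
\sum_{x',y'\in T_{xy}}e^{-c|x'-y'|}\,\m[\Psi(|\nabla_{x'y'}f|)].\label{mv2}
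\end{align}
\end{lm}
\begin{proof}
Take a self-avoiding path of $n\le R|x-y|$ steps from $x$ to $y$, and suppose
that $\eta_x=1$, $\eta_y=0$. Move the first hole on the path back to $x$. Then
move the second hole back to the original position of the first, and so on. This
produces $\eta^{xy}$ and uses each bond once. Each intermediate configuration
differs from $\eta$ at no more than three sites of the path. So it has comparable
probability, and arises from at most $Cn^3$ configurations $\eta$. Schwarz's
inequality gives \eqref{mv1}.

For \eqref{mv2} we may assume that $|x-y|$ is large. Choose non-interacting sites
$x=x_0,\dots,x_n=y$ in $T_{xy}$ with $|x_i-x_j|\asymp|i-j|$. Mark the interior
ones as above, and declare $x$ and $y$ free. The transposition of $x$ and $y$ is
a product of at most $2n$ transpositions of consecutive free sites, in which each
pair occurs at most twice. Permuting the free spins changes the joint probability
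of $\eta$ and the free set by a bounded factor, which comes from the two
endpoints. By convexity,
\[
\m\big[\Psi(|\nabla_{xy}f|/2n)\big]\le\frac Cn\sum_{i<j}
\m\big[\mathrm{Prob}(x_i,x_j\text{ are consecutive free sites}\mid\eta)\,
\Psi(|\nabla_{x_ix_j}f|)\big].
\]
The conditional probability is at most $(1-c)^{j-i-1}$.
\end{proof}

From now on the free set is chosen as follows. Toss a fair coin at each point of
$\Z^d$. Retain the sites showing heads such that all other points within distance
$R$ show tails, and mark these as above. Uniformly in $(\omega,\eta)$, a cube of
large side $n$ contains at least $cn^d$ free sites, except with probability
$e^{-cn^d}$. Let $X_i$ be the free site nearest to $i$, with ties broken in a
translation-invariant way. Let $\mathsf b_i(\omega,\eta)$ be the mean of
$\eta_{X_i}$ over the marks. It is approximated exponentially well by local
functions, and (F) gives $P[\mathsf b_0]=q$ for every Gibbs state.

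The point of this construction is that the gradient of $\mathsf b$ is exactly a
sum of long-jump currents. Given $(\omega,\eta)$, the probability that $X_0=x$
and $X_{e_k}=y\neq x$ equals $\theta_x\theta_y$ times a function not depending on
$\eta_x,\eta_y$. Since $\theta_x\theta_y(\eta_x-\eta_y)=\kappa^2W_{xy}$, we get
\begin{equation}\label{grad}
\mathsf b_0-\mathsf b_{e_k}=\sum_{x\ne y}k_{xy}W_{xy},\qquad
0\le k_{xy}\le Ce^{-c(|x|+|y|)},
\end{equation}
where $k_{xy}$ is continuous, local, and does not depend on $\eta_x,\eta_y$.

\subsection{A local entropy inequality}\label{entropy}

Let $\mathcal A_\e$ be any events with
$\log\mathbb P_\e(\mathcal A_\e)=o(\e^{-d})$, and put
$\widehat{\mathbb P}=\mathbb P_\e(\,\cdot\mid\mathcal A_\e)$. Let $G_t(\eta)$ be
local and Lipschitz in $t$. The exponential martingale and Jensen's inequality
give
\begin{equation}\label{expm}
\widehat{\mathbb E}\Big[G_t(\eta(t))-G_s(\eta(s))-\int_s^t
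\big(\partial_{t'}G+e^{-G}\mathcal L_\e e^G\big)dt'\Big]\le o(\e^{-d}),
\end{equation}
uniformly in $G$, $s$ and $t$. We mix $\widehat{\mathbb P}$, with weight $\e$,
with a solution started from the Bernoulli measure of mean $1/2$. This preserves
\eqref{expm}, and makes all finite-dimensional marginals of the law $\nu=\nu_t$
of $\eta(t)$ positive. For fixed $\e$ they are Lipschitz in $t$.

Fix a cube $D'\Subset D$, and functions $\gamma\in C^1(\overline{D'})$ and
$\chi\in C^1_c(D')$ with $0\le\chi\le1$. We write $\gamma_x=\gamma(\e x)$, and
$\gamma_b$ for the value at either end of $b$. The same convention applies to
other functions on $D$. Let $\La$ be the set of sites in $\e^{-1}D'$. Let
$\m^\gamma$ be the Gibbs measure on $\La$ with chemical potential $\gamma_x$ and
empty boundary condition. For $S\subset\La$, a subscript $S$ denotes the
marginal, and
\[
f_S=d\nu_S/d\m^\gamma_S,\qquad\mathcal H(S)=\nu[\log f_S].
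\]
Let $N_b$ be the set of sites within distance $R$ of $b$. For $S\supset N_b$, put
\[
\mathcal D_b(S)=\sum_{\eta\in\{0,1\}^S}\big(\nabla_b\sqrt{c_b\nu_S}\big)^2 .
\]
This quantity is bounded and increases with $S$.

Let $T_x$ be independent exponential variables of mean one, with expectation
$\mathbf E$. The soft cutoff is defined by
\[
r_x=\chi_x-\e T_x,\qquad S_r=\{x\in\La:r_x\ge r\},\qquad
r_b=\max\big(0,\min_{x\in N_b}r_x\big).
\]
We set
\[
\overline{\mathcal H}=\mathbf E\int_0^12r\,\mathcal H(S_r)\,dr,\qquad
\overline{\mathcal D}_b=\mathbf E\int_0^{r_b}2r\,\mathcal D_b(S_r)\,dr,\qquad
n_b=\nu(\eta_x\ne\eta_y)\quad(b=\{x,y\}).
\]

\begin{lm}\label{ent}
For $s<t$ and every $A\ge1$,
\[
\e^d\big(\overline{\mathcal H}_t-\overline{\mathcal H}_s\big)
+c\e^{d-2}\int_s^t\sum_b\overline{\mathcal D}_b\le\int_s^t(I_1+I_2+I_3)+o(1),
\]
where $c,C$ do not depend on $\chi,\gamma$, the sums run over $\La$, and
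\begin{align*}
I_1&=C\e^d\sum_b\chi_b^2|\nabla\gamma|_b^2\,n_b,\qquad
I_2=\e^d\sum_x\chi_x^2V_x\,\nu\big[\beta_xe^{\gamma_x+E_x}-\eta_x\big],\\
I_3&=C_{\chi,A}\big(\e^d\mathcal H(\La)\big)^{1/4}
+C_\chi\e^d\sum_{b:|\gamma_b|>A}(1+|\gamma_b|)^2n_b^{1/4}.
\end{align*}
\end{lm}
\begin{proof}
We apply \eqref{expm} to $G=\frac18\mathbf E\int_0^12r\log f_{S_r}\,dr$. The time
derivative of $G$ has $\nu$-mean zero.

For the killing term, Jensen's inequality reduces the estimate to
$\nu[\eta_x(f_S(\eta\setminus x)/f_S(\eta)-1)]$ with $x\in S$. This is bounded.
It equals $\nu[\beta_xe^{\gamma_x+E_x}-\eta_x]$ when $S$ contains all sites
within distance $R$ of $x$, which fails on a set of $r$ of mean length $O(\e)$.
This gives $I_2$.

For a bond $b$, let $I_b=(r_b,\max_{x\in b}r_x]$ and $m_b=\mathbf Er_b^2$.
Detailed balance gives $8\nabla_bG=A_1+A_2+A_3$, where
\begin{gather*}
A_1=\mathbf E\int_0^{r_b}2r\,\nabla_b\log(c_b\nu_{S_r})\,dr,\qquad
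A_2=-m_b\nabla_b\sum_x\gamma_x\eta_x,\\
A_3=\mathbf E\int_{I_b}2r\,\nabla_b\log f_{S_r}\,dr .
\end{gather*}
By convexity,
$e^{\nabla_bG}-1\le\frac14(e^{A_1/2}-1)+\frac14(e^{A_2/2}-1)+\frac12(e^{A_3/4}-1)$.
Jensen's inequality gives
$\nu[c_b(e^{A_1/2}-1)]\le-\frac12\overline{\mathcal D}_b$. The function $A_2$
changes sign under the exchange, and
$m_b\mathcal D_b(N_b)\le\overline{\mathcal D}_b$. Schwarz's inequality thus gives
\[
\nu[c_b(e^{A_2/2}-1)]\le\overline{\mathcal D}_b/100
+C\e^2\chi_b^2|\nabla\gamma|_b^2n_b+o(\e^2).
\]

We turn to $A_3$. Let $4\vartheta=\mathbf E\int_{I_b}2r\,dr\le C_\chi\e$. For a
set $S$, put $Y=\nabla_b\log f_S$ and $K(S)=\nu[Y_+^2e^{\vartheta Y_+}]$. Pair a
configuration on $S\cup N_b$ at which $Y\ge0$ with its image under the exchange.
Let $F$ and $F'$ be the corresponding values of $c_b\nu_{S\cup N_b}$. Then
\[
F(e^{\vartheta Y}-1)+F'(e^{-\vartheta Y}-1)
\le2\vartheta Y\sqrt F\,|\sqrt F-\sqrt{F'}|+F\vartheta^2Y^2e^{\vartheta Y}.
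\]
Summing over the pairs and using Jensen's inequality, we find
\begin{equation}\label{A3}
\nu[c_b(e^{A_3/4}-1)]\le C\,\mathbf E\int_{I_b}r
\Big(\sqrt{\mathcal D_b(S_r\cup N_b)K(S_r)}+\vartheta K(S_r)\Big)dr .
\end{equation}
We have $|\nabla_b\log\m^\gamma_S|\le C(1+|\gamma_b|)$. Also
$(\nabla_b\log\nu_S)_+$ has an exponential tail under $\nu$, because a ratio
$\nu_S(\text{flipped }\eta)/\nu_S(\eta)$ has mean one. Hence, for small $\e$,
\begin{equation}\label{K1}
K(S)\le C(1+|\gamma_b|)^2n_b^{1/2}.
\end{equation}
For $r\in I_b$ we have $r\le r_b+|I_b|$. If $r_b>0$, then
$\mathcal D_b(S_r\cup N_b)\le\mathcal D_b(S_{r_b})$, and moreover
$\mathbf E[r_b^2\mathcal D_b(S_{r_b})]\le\overline{\mathcal D}_b$. We also have
$\mathbf E|I_b|^3\le C_\chi\e^3$. By \eqref{K1} and Schwarz's inequality, the
right-hand side of \eqref{A3} is at most
\[
\overline{\mathcal D}_b/100+C_\chi\e^2(1+|\gamma_b|)\sqrt{\mathcal E_b},\qquad
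\mathcal E_b:=\e^{-1}\mathbf E\int_{I_b}K(S_r)\,dr .
\]
When $|\gamma_b|>A$, the bound \eqref{K1} gives the second term of $I_3$.

Suppose now that $|\gamma_b|\le A$. The conditional probabilities of the spins
near $b$ under $\m^\gamma$ are then bounded below. Put
$\delta_x(S)=\mathcal H(S)-\mathcal H(S\setminus x)$, which is at most $C_A$ for
$x\in b$. Since the squared Hellinger distance is bounded by the relative
entropy,
\begin{align*}
K(S)&\le C\m^\gamma[(\nabla_b\sqrt{f_S})^2]\\
&\le C_A\sum_{x\in b\cap S}
\m^\gamma\big[(\sqrt{f_S}-\sqrt{f_{S\setminus x}})^2\big]
\le C_A\sum_{x\in b\cap S}\delta_x(S).
\end{align*}
Write $r=\chi_x-\e v$ and $\phi_x(v)=\mathbf E\,\delta_x(S_r\cup x)$. The entropy
increment at the moment when $x$ enters $S_r$ has mean
$\bar\delta_x=\int_0^{\chi_x/\e}e^{-v}\phi_x(v)\,dv$. These increments telescope,
so $\sum_x\bar\delta_x\le\mathcal H(\La)$. The event $r>r_b$ has probability at
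most $C_\chi e^{-v}$. Therefore
\[
\mathcal E_b\le C_{\chi,A}\sum_{x\in b}\int_0^{\chi_x/\e}
\min\big(e^{-v},\phi_x(v)\big)\,dv
\le C_{\chi,A}\sum_{x\in b}\bar\delta_x^{1/2}.
\]
In the last step we split the integral at $v=-\frac12\log(\bar\delta_x\wedge1)$.
H\"older's inequality now gives the first term of $I_3$.
\end{proof}

Take $\gamma=0$, and take $\chi=1$ on a cube $D''\Subset D'$. Let $\m$ be the
Gibbs measure with $\la=0$ on the sites of $\e^{-1}D''$, and let $f_t$ be the
density of the corresponding marginal of $\nu_t$. With probability tending to
one, $S_{1/2}$ contains all these sites. Since $\mathcal H\le C\e^{-d}$, Lemma
\ref{ent} yields
\begin{equation}\label{energy}
\limsup_{\e\searrow0}\ \e^{d-2}\int_0^T\sum_b\m[c_b(\nabla_b\sqrt{f_t})^2]\,dt\le C .
\end{equation}
The sum is over bonds with $N_b\subset\e^{-1}D''$. The constant does not depend
on the events $\mathcal A_\e$.

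\subsection{Local equilibrium and the two-scale limit}\label{two}

Suppose that $\Psi_t$ depends on $O(\e^{-d})$ spins, with
$\nabla_b\Psi=O(\e^{d+1})$ and $\partial_x\Psi=O(\e^d)$. Apply \eqref{expm} to
$\pm\delta\e^{-d}\Psi$, and let $\e\to0$ and then $\delta\to0$. This gives
\begin{equation}\label{dynkin}
\widehat{\mathbb E}\Big[\Psi_t(\eta(t))-\Psi_s(\eta(s))
-\int_s^t(\partial_{t'}+\mathcal L_\e)\Psi\,dt'\Big]\longrightarrow0,
\end{equation}
uniformly in $s,t$. By \eqref{ibp} and \eqref{energy} it follows that
\begin{equation}\label{equi}
\big|\widehat{\mathbb E}\lan\pi^\e_t-\pi^\e_s,\varphi\ran\big|
\le C_\varphi|t-s|^{1/2}+o(1),\qquad\varphi\in C_c^\infty(M).
\end{equation}
The same bound holds after any further conditioning of non-vanishing
probability. Therefore
$|\lan\pi^\e_t-\pi^\e_s,\varphi\ran|\le2C_\varphi|t-s|^{1/2}$ with probability
tending to one, for $s\ne t$.

The vector $(\pi_t^\e)_{t\in\mathbb Q\cap[0,T]}$ takes values in a compact
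metrizable space. We condition it to lie in a set whose diameter tends to zero
sufficiently slowly. This shrinks $\mathcal A_\e$ while keeping
$\log\mathbb P_\e(\mathcal A_\e)=o(\e^{-d})$. After passing to a subsequence, we
may thus assume that
\begin{equation}\label{det}
\pi^\e_t\to u_t\mu\quad\text{in $\widehat{\mathbb P}$-probability, for every }t\le T,
\end{equation}
where $u$ is deterministic, $[0,1]$-valued and weakly continuous in $t$. Our aim
is to show that $u$ solves \eqref{pde}. We pass to further subsequences without
comment, and write $\la=\la(u_t(z))$ and $q=q(\la)$.

\begin{lm}\label{loc}
There are Gibbs states $P_{t,z}$ at $\la(u_t(z))$ such that, for continuous local
$F$ and continuous $\varphi$ with compact support,
\[
\e^d\int\sum_x\varphi(t,\e x)\nu_t[\tau_xF]\,dt\longrightarrow
\iint\varphi\,P_{t,z}[F]\,dz\,dt .
\]
\end{lm}
\begin{proof}
Consider the joint limit of the time, the position $\e x$, the field
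$\e^d\sum_y\alpha_y\delta_{\e y}$ and the local picture $\tau_x(\omega^\e,\eta)$.
The limit field has a bounded random density $\mathsf a$. Given
$(t,z,\mathsf a)$, the law $P$ of the local picture is stationary. Its first
marginal is $Q_z$ by \eqref{erg}, and $P[\eta_0]=\rho_t(z)$ by \eqref{det}.

By \eqref{mv1}, \eqref{mv2} and \eqref{energy},
\[
\e^d\int\sum_x\m[(\nabla_{x,x+v}\sqrt{f_t})^2]\,dt\le C\e^2|v|^2,
\]
where $\e x$ ranges over a compact subset of $D''$. Apply \eqref{ibp} to the pair
$(x,x+v)$. As test function take $\tau_xG$, with $G$ local and not depending on
$\eta_0$, multiplied by a continuous function of $t$, $\e x$ and the field. The
dependence of the field on $\eta_x$ and $\eta_{x+v}$ is negligible. Average over
$|v|\le\delta/\e$, and let $\e\to0$ and then $\delta\to0$. Lebesgue's
differentiation theorem gives
\[
(\bar\rho-\rho_t(z))\,P[G\alpha_0]=\mathsf a(z)\,P[G\beta_0]
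\]
almost everywhere. As $\mathsf a+\bar\rho-\rho\ge c$, this is \eqref{gnz}. By
\eqref{state}, the chemical potential of $P$ is $\la(u_t(z))$, whatever
$\mathsf a$ is. It remains to integrate out $\mathsf a$.
\end{proof}

Let $P$ be a Gibbs state. A {\it closed form} is a family
$\xi_{xy}\in L^2(P)$, indexed by unordered pairs and vanishing unless $x,y$ are
sites, with two properties. First, $\xi_{x+i,y+i}=\tau_i\xi_{xy}$. Second, for
each finite $B$ there is a function $f(\omega,\eta)$ with $\xi_{xy}=\nabla_{xy}f$
for all sites $x,y\in B$. Examples are
\[
e^{\mathbf p}_{xy}=\mathbf p\cdot(y-x)(\eta_x-\eta_y)\quad(\mathbf p\in\R^d),
\]
and the {\it exact forms} $\nabla\Gamma_F$, where now $\Gamma_F=\sum_x\tau_xF$
with $F$ bounded and local. Put
\[
\lan\xi,\zeta\ran=\tfrac14\sum_yP[c_{0y}\xi_{0y}\zeta_{0y}],\qquad
\ell_k(\xi)=\sum_{x\ne y}P[k_{xy}\alpha_x\beta_y\xi_{xy}],
\]
with $k_{xy}$ from \eqref{grad}, and let $\|\xi\|^2=\lan\xi,\xi\ran$. We write
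$\|\cdot\|_2$ for $L^2$ norms of functions. By \eqref{mv1},
$\|\xi_{xy}\|_2\le C|x-y|^C\|\xi\|$. Hence
\begin{equation}\label{ell}
|\ell(\xi)|^2\le Cq(1-q)\|\xi\|^2,\qquad
\|e^{\mathbf p}\|^2\le Cq(1-q)|\mathbf p|^2 .
\end{equation}

When the Gibbs measure is unique, \eqref{sigma} translates into
\begin{equation}\label{sigz}
\inf_F\|e^{\mathbf p}+\nabla\Gamma_F\|^2
=\bar\rho\,\sigma(\la)\,g^{ij}(z)\mathbf p_i\mathbf p_j .
\end{equation}
Indeed, replacing positions by labels changes $e^{\mathbf p}$ by an exact form.
An integral over $\R^d$ is a sum over $\Z^d$ of integrals over a cell.
Conversely, averaging a sum over the position of the grid produces an integral
and does not increase the norm. The infimum is a quadratic form in $\mathbf p$,
which is scalar in an orthonormal frame by isotropy. Finally, the factor
$w^{2/d}$ in the rates cancels the square of the length scale $w^{-1/d}$.

\begin{lm}\label{form}
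For almost every $(t,z)$ there is a closed form $\xi$ for $P_{t,z}$, with
$\|\xi\|$ square integrable on $[0,T]\times K$ for compact $K\subset D$, such
that the following hold in the sense of distributions.
\begin{enumerate}
\item[\rm(a)] $\partial_t\rho+{\rm div}\,j=-V\rho$, where
$\mathbf p\cdot j=-\lan\xi,e^{\mathbf p}\ran$. The field $j$ is the weak limit of
the currents $(2\e)^{-1}\sum_y(y-x)\nu_t[c_{xy}(\eta_x-\eta_y)]$.
\item[\rm(b)] $\xi$ is orthogonal to all exact forms.
\item[\rm(c)] $\nabla q=\ell(\xi)$.
\end{enumerate}
\end{lm}
\begin{proof}
Let $G(t,z,\omega,\eta)$ be continuous, local, compactly supported in $z$, and
not dependent on $\eta_x,\eta_y$. By \eqref{ibp}, \eqref{mv1}, \eqref{energy} and
Lemma \ref{loc}, the quantity
\[
\e^{d-1}\int\sum_i\nu_t\big[\tau_i\big(G(t,\e i,\cdot)W_{xy}\big)\big]dt
\]
is asymptotically bounded by
$C|x-y|^C(\iint P_{t,z}[G^2\alpha_x\beta_y])^{1/2}$. By the Riesz theorem it
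converges along a subsequence to
\begin{equation}\label{xi}
-\iint P_{t,z}[G\alpha_x\beta_y\xi_{xy}]\,dz\,dt .
\end{equation}
This defines $\xi_{xy}$ on $\{\eta_x=1,\eta_y=0\}$. We extend it by
$\xi_{xy}(\eta^{xy})=-\xi_{xy}(\eta)$. Shifting the index $i$ shows that
$\xi_{x+i,y+i}=\tau_i\xi_{xy}$.

To see that $\xi$ is closed, fix a finite $B$. For a pattern $\varsigma$ on $B$,
put $I_\varsigma=\1_{\eta_B=\varsigma}\,e^{H(\eta)-H(\eta\setminus B)}$. If
$\varsigma_x=1$ and $\varsigma_y=0$, then
$I_\varsigma-I_{\varsigma^{xy}}=G'W_{xy}$, where $G'$ does not depend on
$\eta_x,\eta_y$ and $G'\alpha_x\beta_y=I_\varsigma$. These differences add up to
zero along any cycle of patterns. The measure $I_\varsigma P$, viewed on the
variables other than $\eta_B$, depends only on the particle number of
$\varsigma$. Testing with functions of those variables, we conclude from
\eqref{xi} that $\xi$ sums to zero along each cycle.

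If $A_b$ is a stationary family of continuous local functions which change sign
under the exchange, then \eqref{xi} shows that $\e^{d-1}\sum_b\nu_t[c_bA_b]$,
tested in space and time, converges to $-\lan\xi,A\ran$. Now (a) is
\eqref{dynkin} for $\Psi=\e^d\sum\varphi(t,\e x)\eta_x$. For continuous $F$,
(b) is \eqref{dynkin} for $\Psi=\e^{d+1}\sum\varphi(t,\e x)\tau_xF$, and general
$F$ follow by density.

For (c), multiply the translate of \eqref{grad} by $\e^{d-1}\varphi(t,\e i)$,
take the $\nu_t$-mean, sum over $i$ and integrate in $t$. Here we restrict
$\mathsf b_i$ to distance $(\log\e)^2$ from $i$, with an error smaller than any
power of $\e$. After summation by parts, the left-hand side tends to
$\iint q\,\partial_k\varphi$. The right-hand side tends to
$-\iint\varphi\,\ell_k(\xi)$, the series converging uniformly by \eqref{mv1}.
\end{proof}

\subsection{Closed forms at regular chemical potentials}\label{closed}

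In this subsection $\la$ is regular, $P$ is the Gibbs state, and constants may
depend on $\la$. We use $E$ for expectation including the marks.

\begin{lm}\label{slope}
For every closed form $\xi$ there is $\mathbf p$ such that
$\zeta=\xi-e^{\mathbf p}$ satisfies $\|\zeta_{0y}\|_2=o(|y|)$. For any such
$\mathbf p$ we have $\ell(\xi)=q(1-q)\mathbf p$.
\end{lm}
\begin{proof}
Let $Y_i$ be the vacant site nearest to $i$. Its distance from $i$ has
exponential tails. Put $v(i,i')=\xi_{Y_iY_{i'}}(\eta\cup Y_i)$, and $v=0$ if
$Y_i=Y_{i'}$. For a potential $f$ of $\xi$, this equals
$f(\eta\cup Y_{i'})-f(\eta\cup Y_i)$. So $v$ is a stationary additive cocycle. It
is integrable by Schwarz's inequality and the polynomial bound on
$\|\xi_{xy}\|_2$.

Let $\mathbf p_k=E\,v(0,e_k)$. The cocycle of $e^{\mathbf p}$ is
$\mathbf p\cdot(Y_{i'}-Y_i)$, so the cocycle $v'$ of $\zeta$ has mean zero. The
$L^1$ limit of $v'(0,ne_k)/n$ is invariant under all shifts, by additivity, and
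thus vanishes. Summing along the axes gives $E|v'(0,y)|=o(|y|)$. Restricting to
the event that $0$ and $y$ are vacant sites, we get $E|\zeta_{0y}|=o(|y|)$. By
\eqref{mv2} with $\Psi(s)=(s-A)_+^2$ and dominated convergence, the variables
$\zeta_{0y}^2/|y|^2$ are uniformly integrable. This proves the first assertion.

Put $\ell(i,i')=E[\eta_{X_i}(1-\eta_{X_{i'}})\xi_{X_iX_{i'}}]$, so that
$\ell_k(\xi)=\ell(0,e_k)$. Given three points $i,i',i''$, condition on $\omega$,
on the free set, on the other spins, and on the total number of particles at
$X_i,X_{i'},X_{i''}$. By (F) these spins are exchangeable. The conditional mean
in $\ell(i,i')$ is therefore that of $(\eta_{X_{i'}}-\eta_{X_i})f$, for a
potential $f$ on the three sites. Hence $\ell$ is additive, and
$\ell(0,ne_k)=n\ell_k(\xi)$. For $\zeta$ the left-hand side is $o(n)$, so
$\ell(\zeta)=0$. Finally, (F) and stationarity give
$\ell_k(e^{\mathbf p})=q(1-q)E[\mathbf p\cdot(X_{e_k}-X_0)]=q(1-q)\mathbf p_k$.
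\end{proof}

\begin{pr}\label{exact}
A closed form $\zeta$ with $\|\zeta_{0y}\|_2=o(|y|)$ is a limit of exact forms.
\end{pr}
\begin{proof}
{\it Step 1: a reservoir.} Let $\La=\La_L$. Let $\mathsf F$ be the set of free
sites in $\La_{3L}\setminus\La_{2L}$, and put $n=\sharp\mathsf F$. Up to an
exponentially small probability, $n\asymp L^d$. Let $\mathcal G$ be generated by
$\omega$, $\mathsf F$ and the spins outside $\La\cup\mathsf F$. Given
$\mathcal G$, the configuration $\varsigma=\eta_\La$ has a Gibbs law $\m$, and
the spins in $\mathsf F$ are independent Bernoulli variables, independent of
$\varsigma$. Let $N$ be the number of particles in $\mathsf F$, let $|\varsigma|$
be the number in $\La$, and put $K=|\varsigma|+N$.

Take a potential of $\zeta$ on $\La_{3L}$. Let $G(\varsigma,k)$ be its average
over all arrangements of $k$ particles in $\mathsf F$. For a site $x\in\La$, put
\[
U_x=(1-\varsigma_x)\1_{N\ge cL^d}\big(G(\varsigma\cup x,N-1)-G(\varsigma,N)\big).
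\]
The last factor is a conditional mean of $\zeta_{xy}$, with $y$ uniform among the
occupied sites of $\mathsf F$. Thus
\[
E[U_x^2\mid\omega]\le CB_x,\qquad B_x:=L^{-d}\sum_{y\in\La_{3L}}P^\omega[\zeta_{xy}^2],
\qquad\max_{x\in\La}EB_x=o(L^2).
\]
Let $\mathsf e(x')=\sum_{y'}e^{-c|x'-y'|}P^\omega[\zeta_{x'y'}^2]$, a stationary
integrable field. By \eqref{mv2},
\[
B_x\le CL\sum_{x'\in\La_{4L}}\mathsf e(x')(1+|x-x'|)^{1-d}.
\]
For $s<d/(d-1)$, the normalized $\ell^s(\La)$ norm of $B/L^2$ is therefore
bounded in probability. For $s=1$ it tends to zero, so by interpolation it tends
to zero for $s=2d/(2d-1)$. H\"older's inequality gives
\begin{equation}\label{wU}
E\Big[\sum_{x\in\La}\mathsf w^L_xU_x^2\,\Big|\,\mathcal G,K\Big]=o(L^{d+2})
\quad\text{in probability}.
\end{equation}

{\it Step 2: the potential is small.} Put
$G_K(\varsigma)=G(\varsigma,K-|\varsigma|)$, defined arbitrarily when
$K-|\varsigma|\notin[0,n]$. Let $g_*=g_*(\mathcal G,K)$ be its median under $\m$.
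We claim that
\begin{equation}\label{small}
g_0:=G(\varsigma,N)-g_*=o(L^{d/2+1})\quad\text{in probability}.
\end{equation}
Let $\bar N=\m[|\varsigma|]$. By \eqref{poin} and Chebyshev's inequality, outside
an event of probability $C/A+o(1)$ we have
\[
\Var_\m|\varsigma|\le\sum_x\mathsf w_x^L\le AL^d,\qquad|K-\bar N-nq|\le AL^{d/2}.
\]
Let $\m^K$ be the law of $\varsigma$ given $\mathcal G$ and $K$. Its density with
respect to $\m$ is proportional to the binomial probability of $K-|\varsigma|$.
By the local central limit theorem, $\m^K\le C_A\m$ everywhere, and
$\m\le C_{A,A'}\m^K$ on the set
$\{\big||\varsigma|-\bar N\big|\le3A'L^{d/2}\}$.

Let $\Theta$ be the piecewise linear function of $\big||\varsigma|-\bar N\big|$
which equals $1$ up to $A'L^{d/2}$ and vanishes beyond $2A'L^{d/2}$. For
$\delta>0$, apply \eqref{poin} to
\[
f=\Theta\min\big(1,(G_K-g_*)_\pm/(\delta L^{d/2+1})\big).
\]
This function vanishes with probability at least $1/2$, so
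$\m[f^2]\le2\Var_\m f$. Near the support of $\Theta$ we have
$\partial_xG_K=U_x$ when $\varsigma_x=0$. By \eqref{wU},
$\m[f^2]\le o(1)+CA/A'^2$. Also $\m(\Theta<1)\le A/A'^2$. Letting $L$, $A'$ and
$A$ tend to infinity in this order proves \eqref{small}.

{\it Step 3: truncation.} Choose $\delta_L\to0$ so slowly that
$|g_0|\le\delta_LL^{d/2+1}$ with probability tending to one. Let $\hat g$ be the
truncation of $g_0$ at this level, and put
$g_1=E[\hat g\mid\omega,\eta_{\La_{L+R}}]$. Uniformly over bonds $b$ and sites
$x$ in $\La_{L/2}$,
\begin{equation}\label{g1}
\|g_1\|_\infty=o(L^{d/2+1}),\qquad\|\nabla_bg_1-\zeta_b\|_2=o(1),\qquad
\|\partial_xg_1\|_2=o(L).
\end{equation}
To check this, note that $\nabla_b$ and $\partial_x$ commute with the last
conditional expectation. We have
$\nabla_bg_0=E[\zeta_b\mid\mathcal G,\varsigma,N]$, which is close to $\zeta_b$
by martingale convergence. Truncation does not increase gradients, and changes
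them only on an event of vanishing probability. This gives the second estimate.

For the third, regard $\hat g$ as a function of $(\varsigma,N)$. If
$\varsigma_x=0$ and $N\ge cL^d$, then
$|\hat g(\varsigma\cup x,N-1)-\hat g(\varsigma,N)|\le|U_x|$, since the two
arguments have the same $K$. The laws of $N$ and $N-1$ differ by $O(n^{-1/2})$ in
total variation. So replacing $N-1$ by $N$ costs
$C\|\hat g\|_\infty L^{-d/2}=o(L)$ after averaging over $N$.

{\it Step 4: removal of the boundary.} Let
$F_r=E[g_1\mid\omega,\eta_{\La_r}]$. By orthogonality of martingale increments,
there is $r\in[L/4,L/3]$ with $\|F_{r+R}-F_r\|_2^2=o(L^{d+1})$.

For a site $x\in\La_r\setminus\La_{r-R}$, put
$O_x=\sum_{y\notin\La_r}J_{xy}\eta_y$. Let $\mathsf B$ be the symmetric
stochastic $2\times2$ matrix with small off-diagonal entries $\kappa'$. Since
$O_x$ is bounded, for small $\kappa'$ we can write
\[
e^{\eta_xO_x}=\sum_{Y\in\{0,1\}}\mathsf B(\eta_x,Y)\,\mathsf C(Y,O_x)
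\quad\text{with }c\le\mathsf C\le C .
\]
Given $(\omega,\eta)$, sample independent variables $Y_x$ with probabilities
proportional to these two summands. Given $Y$, the spins inside and outside
$\La_r$ are independent. Hence $\tilde F=E[g_1\mid\omega,\eta_{\La_r},Y]$
satisfies $\|\partial_x\tilde F\|_2=o(L)$ for all $x\in\La_r$. Put
$F=E[\tilde F\mid\omega,\eta]$, which depends only on the spins in $\La_{r+R}$.
Since $Y$ is generated from those spins,
\[
\|\tilde F-F\|_2\le\|\tilde F-F_r\|_2\le\|F_{r+R}-F_r\|_2 .
\]
Flipping $\eta_x$ changes the conditional laws only of the $Y_y$ with
$|y-x|\le R$, and only by bounded factors. Therefore
\[
\|\partial_xF\|_2\le o(L)+C\big\|E[\tilde F-F\mid\omega,\eta,(Y_y)_{|y-x|\le R}]\big\|_2 .
\]
By the conditional independence of the $Y_y$, the squares of the last norms add
up to at most $C\|\tilde F-F\|_2^2$. Schwarz's inequality gives
\[
\sum_{x\in\La_{r+R}\setminus\La_{r-2R}}\|\partial_xF\|_2=o(L^d).
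\]
So the bonds not contained in $\La_{r-R}$ contribute $o(L^d)$ to
$\sum_b\|\nabla_bF\|_2$. For $b\subset\La_{r-R}$, the operator $\nabla_b$ commutes
with both conditional expectations. By \eqref{g1} and martingale convergence,
$\|\nabla_bF-\zeta_b\|_2$ tends to zero on average over these bonds. Averaging
over translations, we obtain $\|\nabla\Gamma_F/\sharp\La_r-\zeta\|\to0$.
Finally, $F$ can be approximated in $L^2$ by bounded functions of the same spins
which are also local in $\omega$.
\end{proof}

Exact forms are bounded, so $\ell$ vanishes on them by Lemma \ref{slope}. Thus
\eqref{ell} gives
$q(1-q)|\mathbf p|^2\le C\|e^{\mathbf p}+\nabla\Gamma_F\|^2$, with $C$
independent of $\la$. This is the lower bound in \eqref{sigmab}.

Now return to the form $\xi$ of Lemma \ref{form}, at a point $(t,z)$ where $\la$
is regular. By (c), Lemma \ref{slope} and Proposition \ref{exact}, it differs
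from $e^{\mathbf p}$, with $\mathbf p=\nabla q/(q(1-q))$, by a limit of exact
forms. By (b), it is the projection of $e^{\mathbf p}$ on the orthogonal
complement of the exact forms. Polarizing \eqref{sigz}, we obtain Fick's law
\begin{equation}\label{fick}
j^i=-\bar\rho\,\frac{\sigma(\la)}{q(1-q)}\,g^{ik}\partial_kq
\qquad\text{almost everywhere on }\{\la\text{ is regular}\}.
\end{equation}

\subsection{The current at exceptional chemical potentials}

No mixing is used in this subsection. Let $\mathsf f$ be the Legendre transform
of $\mathsf p$, and put
$\mathsf h(\rho|\gamma)=\mathsf f(\rho)-\gamma\rho+\mathsf p(\gamma)$.

\begin{lm}\label{dens}
Let $O\subset D'$ be Jordan measurable, and let $S$ be the set of sites in
$\e^{-1}O$. As a function of $t$, $\e^d\mathcal H_t(S)$ converges weakly to
$\int_O\mathsf h(\rho_t|\gamma)\,dz$.
\end{lm}
\begin{proof}
Let $H_S$ be the energy within $S$, and let $\Ent$ denote Shannon entropy. By
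\eqref{erg} and the additivity of $\log Z$ up to surface terms,
\[
\e^d\mathcal H_t(S)=\e^d\big(\nu_t[H_S]-\Ent(\nu_{t,S})\big)
-\int_O\big(\gamma\rho_t-\mathsf p(\gamma)\big)\,dz+o(1).
\]
We must show that the first term on the right tends to $\int_O\mathsf f(\rho_t)$.
The lower bound follows from $\mathcal H\ge0$ by optimizing over $\gamma$.

For the upper bound, tile $S$ by cubes $B$ of side $l$, discarding those near its
boundary. Let $N_B$ be the particle number in $B$. The chain rule gives
\[
\Ent(\nu_S)\ge\sum_B\Ent(\eta_B\mid\eta_{S\setminus B},N_B).
\]
By \eqref{energy} and \eqref{mv1}, these conditional laws converge in total
variation to canonical Gibbs measures, on average over $B$ and $t$. Hence, on
average,
\[
\nu[H_B]-\Ent(\eta_B\mid\eta_{S\setminus B},N_B)
\le-\nu[\log Z_B^{\rm can}(N_B)]+Cl^{d-1}+o(1),
\]
where $Z_B^{\rm can}$ is the canonical partition function with empty boundary
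condition. After averaging over shifts of the tiling, Lemma \ref{loc} allows us
to replace $\nu$ by $P_{t,z}$. For finite $\la$, the probability that $N_B=k$
under $P^\omega_{t,z}$ equals $e^{\la k}Z^{\rm can}_B(k)/Z_B(\la)$, up to a factor
$e^{O(l^{d-1})}$. The entropy of $N_B$ is at most $\log(l^d+1)$. Therefore
\[
-l^{-d}P_{t,z}[\log Z_B^{\rm can}(N_B)]\le\la\rho-\mathsf p(\la)+O(1/l)
=\mathsf f(\rho)+O(1/l).
\]
The bound by $\mathsf f(\rho)+O(1/l)$ is immediate for the empty and the full
state. Let $l\to\infty$.
\end{proof}

\begin{pr}\label{null}
We have $j=0$ almost everywhere on $\{\nabla q=0\}$.
\end{pr}
\begin{proof}
By \eqref{ell} and Lemma \ref{form},
\begin{equation}\label{jq}
|j|^2+|\nabla q|^2\le Cq(1-q)\|\xi\|^2 .
\end{equation}
In particular $j=0$ on $\{q=0\}\cup\{q=1\}$. On that set we interpret products
with $j$ or $\nabla q$ as zero.

We pass to the limit in Lemma \ref{ent}. For almost every $r$, the set
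$\{\chi\ge r\}$ is Jordan measurable, and $S_r$ differs from its discretization
by $o(\e^{-d})$ sites in mean. So Lemma \ref{dens} gives
$\e^d\overline{\mathcal H}\to\int\chi^2\mathsf h(\rho|\gamma)$. We also have
$\overline{\mathcal D}_b\ge c\,m_b\,\nu[c_b(\eta_x-\eta_y)]^2$ and
$m_b=\chi_b^2+o(1)$. Using Lemma \ref{loc}, weak lower semicontinuity and the
concavity of $s^{1/4}$, we obtain, as distributions in $t$,
\begin{align}
\frac d{dt}\int\chi^2\mathsf h(\rho|\gamma)+c\int\chi^2|j|^2
&\le C\int\chi^2q(1-q)|\nabla\gamma|^2
+\int\chi^2VP_{t,z}[\beta_0e^{\gamma+E_0}-\eta_0]\notag\\
&\quad+C_{\chi,A}\Big(\int_{D'}\mathsf h(\rho|\gamma)\Big)^{1/4}\notag\\
&\quad+C_\chi\int_{\{|\gamma|\ge A\}}(1+|\gamma|)^2(q(1-q))^{1/4}.\label{macro}
\end{align}

Let $\la_n$ be the truncation of $\la$ at $\pm n$. It is the derivative of the
convex function $\mathsf f_n(\rho)=\sup_{|s|\le n}(s\rho-\mathsf p(s))$. As a
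Lipschitz function of $q$, it belongs to $L^2_tH^1_{\rm loc}$. Convexity places
each time increment of $\int\chi^2\mathsf f_n(\rho)$ between the pairings of the
increment of $\rho$ with $\chi^2\la_n$ at the two endpoints. Taking difference
quotients in Lemma \ref{form}(a), as in \cite{AL83}, gives
\[
\frac d{dt}\int\chi^2\mathsf f_n(\rho)
=\int j\cdot\nabla(\chi^2\la_n)-\int\chi^2V\rho\la_n .
\]
As $n\to\infty$, $\mathsf f_n\to\mathsf f$ uniformly. By \eqref{jq}, the first
integrand on the right is dominated by $C_\chi(\|\xi\|^2+\|\xi\|)$. Since
$\rho\la$ is bounded below, it follows that $\chi^2V\rho\la$ is integrable and
that the identity holds for $\mathsf f$ and $\la$. Thus
\[
\frac d{dt}\int\chi^2\mathsf h(\rho|\gamma)
=\int j\cdot\nabla\big(\chi^2(\la-\gamma)\big)-\int\chi^2V\rho(\la-\gamma).
\]
With this expression for the derivative, \eqref{macro} holds at almost every $t$,
simultaneously for a countable dense family of $\gamma$.

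Fix such a $t$. Let $\gamma\to\la_n(t,\cdot)$ in $H^1$, boundedly and almost
everywhere, and then let $n\to\infty$. The derivative term tends to zero. So does
$\mathsf h(\rho|\la_n)=\mathsf f(\rho)-\mathsf f_n(\rho)$, uniformly. By
\eqref{gnz}, $P_{t,z}[\beta_0e^{\la_n+E_0}-\eta_0]\le Ce^{-n}$. Since
$|\la_n|\le|\la|$, the last integrand in \eqref{macro} is at most
$\sup_{s\ge A}(1+s)^2e^{-s/4}$. Letting $A\to\infty$, we arrive at
\[
c\int\chi^2|j|^2\le C\int\chi^2\frac{|\nabla q|^2}{q(1-q)} .
\]
The constants do not depend on $\chi$, so the inequality holds pointwise almost
everywhere.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[\bfseries Proof of Theorem \ref{crit}]
The gradient of a Sobolev function vanishes almost everywhere on the preimage of
a Lebesgue null set. By Proposition \ref{null}, both $j$ and $\nabla q$ thus
vanish almost everywhere where $\la$ is not regular. Now $\Phi(u)$ is a Lipschitz
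function of $q$ with derivative $\sigma/(q(1-q))$. Hence \eqref{fick} and the
chain rule give $j^i=-\bar\rho\,g^{ik}\partial_k\Phi(u)$ almost everywhere. In our
chart $\Delta_\mu=\partial_i(g^{ik}\partial_k)$. By Lemma \ref{form}(a), a
partition of unity and weak continuity in time, the limit in \eqref{det} is a
bounded weak solution. Taking $\mathcal A_\e$ to be the whole space proves
existence, and Theorem \ref{uniq} gives uniqueness. We write $\bar u$ for the
solution.

Suppose that \eqref{claim} fails. Along a subsequence, the event in \eqref{claim}
has probability $\exp(-o(\e^{-d}))$. The number of jumps affecting
$\lan\pi^\e,\varphi\ran$ in a time interval of length $\e^3$ is dominated by a
Poisson variable of mean $C\e^{1-d}$. So the probability of an oscillation larger
than $\delta/4$ in some interval of the grid $\e^3\Z$ is at most
$\exp(-c\e^{-d})$. By a union bound, there are times $t_\e\to t$ and a fixed sign
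such that
\[
\mathcal A_\e=\Big\{\pm\Big(\lan\pi^\e_{t_\e},\varphi\ran
-\int\bar u_t\varphi\,d\mu\Big)>\delta/2\Big\}
\]
has probability $\exp(-o(\e^{-d}))$. For these events, the limit in \eqref{det}
differs from $\bar u$ at time $t$, by \eqref{equi}. This contradicts uniqueness.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{main}]
In case (i), apply Theorem \ref{crit} and Theorem \ref{ae} below. In case (ii),
the influence of $\eta_y$ on the conditional law of $\eta_x$ is at most
$|J_{xy}|/4$. Thus Dobrushin's condition holds at every $\la$, with constant
$J_0/4<1$. It implies uniqueness, and by \cite{Wu06} it implies
\[
(1-J_0/4)\Var_\m f\le\sum_x\m\big[\Var(f\mid\eta_y,\ y\ne x)\big].
\]
So every $\la$ is regular, with constant weights.
\end{proof}

\section{Poincar\'e inequality for almost every chemical potential}\label{plane}

In this section $d=2$ and $J\ge0$. By {\bf(C)}, the environment under $Q_z$ is a
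function of i.i.d.\ inputs indexed by $\Z^2$. Its restriction to $\La_n$ is
determined by the inputs in $\La_{2n}$, except with probability $O(n^{-k})$ for
every $k$. We write $E$ for expectation over the environment. The letter $\theta$
now denotes boundary influence.

\begin{tm}\label{ae}
Lebesgue-almost every $\la$ is regular for all the laws $Q_z$.
\end{tm}

\subsection{Decay of the boundary influence}

Let $\eta,\eta'$ be independent Gibbs configurations in a finite set $\La$, at the
same $\la$ and with arbitrary boundary conditions. Put $s=\eta-\eta'$. Given
$\eta+\eta'$, the non-zero values of $s$ form an Ising model with couplings $J/2$
and no field inside $\La$. Attach to the pairs $\{x,y\}$ independent Bernoulli
variables of mean $1-e^{-J_{xy}}$. Call a pair {\it open} if its variable equals
$1$ and $s_x=s_y\ne0$, and {\it blue} if in addition $s_x=1$. As in \cite{CMR98},
reversing $s$ on the open clusters which do not meet $\La^c$ preserves the law.

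Let $\theta_x(\La)$ be the difference of the means of $\eta_x$ under the full and
the empty boundary condition. It decreases with $\La$. By the symmetry just
described, it is the probability of a blue path from $x$ to $\La^c$ when $\eta$ is
full and $\eta'$ is empty outside $\La$. Blue connections are increasing in
$(\eta,-\eta')$, so these boundary conditions maximize their probability. In
particular, under arbitrary boundary conditions,
\begin{equation}\label{arm}
\mathrm{Prob}(\text{there is an open path from $x$ to }\La^c)\le2\theta_x(\La).
\end{equation}
Put $\theta_n=E\,\theta_0(\La_n)$.

\begin{lm}\label{decay}
For almost every $\la$, we have $\theta_n=O(n^{-k})$ for all $k$ and all the laws
$Q_z$.
\end{lm}
\begin{proof}
The logarithms of the partition functions in $\La_n$ with full and empty boundary
conditions differ by at most $Cn$. The derivative of their difference in $\la$ is
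$\sum_x\theta_x(\La_n)\ge\sum_{x\in\La_n}\theta_x(x+\La_{2n})$. Hence
$\int_\R\theta_{2n}\,d\la\le C/n$. By Fatou's lemma,
\begin{equation}\label{fatou}
\liminf_{n\to\infty}n\theta_n<\infty
\end{equation}
for almost every $\la$. This property does not depend on $z$ or on the chart,
because $\theta$ is monotone in the domain and the boxes for different choices
are comparable. Fix such a $\la$.

Let $\mathcal C_n(\omega)$ be the probability of a blue path from $\La_n$ to
$\La_{2n}^c$, under the maximizing boundary conditions outside $\La_{2n}$. Put
$p_n=E\,\mathcal C_n$. We first show that $\liminf p_n=0$.

Let $n=2m$ and $B_k=\La_{3m-kR}$ for $0\le k\le m/R$. Condition on the spins. At
step $k$, reveal the Bernoulli variables of all pairs not contained in $B_k$. Let
$\mathsf n_k$ be the number of sites of $B_k$ joined to $\La_{2n}^c$ by revealed
blue pairs. These sites lie in $B_k\setminus B_{k+1}$. With conditional
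probability at least $e^{-C\mathsf n_k}$, all unrevealed pairs at these sites are
closed. In that case no blue path from $\La_{2n}^c$ reaches $B_{k+1}$.

The annealed mean of $\sum_k\mathsf n_k$ is at most $Cm^2\theta_m$. If
$\sum_k\mathsf n_k\le Am$, then at least half of the steps have
$\mathsf n_k\le CA$. Therefore
\[
p_{2m}\le Cm\theta_m/A+(1-e^{-CA})^{cm}.
\]
Let $m\to\infty$ along a sequence given by \eqref{fatou}, and then let
$A\to\infty$. This gives $\liminf p_n=0$.

Next, a crossing from $\La_{30n}$ to $\La_{60n}^c$ passes near the boundaries of
both $\La_{40n}$ and $\La_{50n}$. Cover their neighborhoods by a bounded number of
translates of $\La_n$. The Markov property and monotonicity give
$\mathcal C_{30n}\le\sum_{x,y}\tau_x\mathcal C_n\cdot\tau_y\mathcal C_n$, where
the sum has a bounded number of terms and $|x-y|\ge10n$. By {\bf(C)},
\[
p_{30n}\le Cp_n^2+O(n^{-k})\quad\text{for every }k .
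\]
Starting from a large scale at which $p_n$ is small, we obtain decay faster than
any power along a geometric sequence. Since $\theta_{2n}\le p_n$ and $\theta_n$ is
monotone, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{ae}}

Fix $\la$ as in Lemma \ref{decay}. Since $\theta_n\to0$, the Gibbs measure is
almost surely unique. It remains to prove \eqref{poin}.

Let $\mathsf R$ be a rectangle whose longer side, say the horizontal one, has
length $a$. Write $\mathsf R=\mathsf R_1\cup\mathsf R_2$, where the left rectangle
$\mathsf R_1$ and the right rectangle $\mathsf R_2$ overlap in a vertical band of
width $\lfloor\sqrt a\rfloor$. We write $\Var_{\mathsf R_i}$ for the conditional
variance given the spins outside $\mathsf R_i$.

\begin{lm}\label{block}
For large $a$ there is $\mathcal K(\omega)$, with
$\|\mathcal K\|_{L^p}\le1+1/a$ for $p=a^{1/10}$, such that for every Gibbs
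measure $\m$ on $\mathsf R$ at $\la$ and every $f$,
\[
\Var_\m f\le\mathcal K\,\m\big[\Var_{\mathsf R_1}f+\Var_{\mathsf R_2}f\big].
\]
\end{lm}
\begin{proof}
Consider the laws of the spins in $\mathsf R\setminus\mathsf R_2$ given two
configurations in $\mathsf R\setminus\mathsf R_1$. Let $\delta(\omega)$ be the
largest total variation distance between them, over all boundary conditions on
$\mathsf R$. The maximal correlation between the two sets of spins is at most
$\sqrt\delta$. The sum of two orthogonal projections has norm at most one plus
the norm of their product. So we may take $\mathcal K=(1-\sqrt\delta)^{-1}$. By
the reversal symmetry, $\delta$ is at most the largest probability, for two
copies in $\mathsf R_1$, of an open path across the band.

Let $m=\lfloor a^{1/10}\rfloor$. The band contains $N\ge ca^{2/5}$ disjoint
vertical strips of width $10m$. In a given strip, let $\Gamma$ consist of the
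points of $\mathsf R$ in its $R$ central columns. For $x\in\Gamma$, put
$n_x=\min(m,{\rm dist}(x,\mathsf R^c)-1)$. Let $t_x$ be the essential supremum of
$1\wedge2\theta_x(x+\La_{n_x})$ given the inputs in $x+\La_{2m}$. Then
$Et_x\le2\theta_{n_x}+O(m^{-j})$ for every $j$. Let $k$ be the least cardinality
of a set $\Gamma_0\subset\Gamma$ with $\sum_{x\in\Gamma\setminus\Gamma_0}t_x\le1/2$.
The variables $k_1,\dots,k_N$ associated with the strips are independent.

Condition on all spins and Bernoulli variables outside a given strip. By
\eqref{arm}, with probability at least $1/2$ no $x\in\Gamma\setminus\Gamma_0$ has
an open path leaving $x+\La_{n_x}$. This event is decreasing in the Bernoulli
variables. With probability at least $e^{-Ck}$, all these variables vanish on the
pairs meeting $\Gamma_0$. If both events occur, the strip is not crossed. Hence
\[
\delta\le\prod_{i\le N}\big(1-\tfrac12e^{-Ck_i}\big),\qquad
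\mathcal K\le4\exp\big(C\min_ik_i\big).
\]

We need two bounds on the law of $k$. First, take $\Gamma_0=\{x:n_x<n_0\}$. The
mean of $\sum_{\Gamma\setminus\Gamma_0}t_x$ is at most
$C\sum_{n\ge n_0}\theta_n+o(1)$. So for some constant $k_0$ we have
$\mathrm{Prob}(k\le k_0)\ge1/2$.

Second, call $x$ bad if $t_x>1/(2Ra)$. At most $Cm$ points have $n_x<m$. Each of
the others is bad with probability at most $a^{-3}$. If $k>C'mj$ with $j\ge1$ and
$C'$ large, there are $j$ bad points of the second kind at mutual distance more
than $4m$. Their badness events are independent, so
$\mathrm{Prob}(k>C'mj)\le(Ra\cdot a^{-3})^j\le a^{-j}$.

Except with probability $e^{-cN}$, at least $N/4$ strips have $k_i\le k_0$, and
then $\delta\le e^{-cN}$. Therefore
\[
E\mathcal K^p\le(1+Ce^{-cN})^p+e^{-cN}e^{Cpm}+\sum_{j\ge1}e^{Cpm(j+1)}a^{-jN}.
\]
Since $pm\le a^{1/5}=o(N)$, the lemma follows.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{ae}]
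We construct weights for all rectangles by induction. Fix a large $a_0$. If both
sides are at most $a_0$, then \eqref{poin} holds with a constant weight
$C(a_0,\la)$. Otherwise choose $s\asymp\sqrt a$ decompositions
$\mathsf R=\mathsf R_{j,1}\cup\mathsf R_{j,2}$ with disjoint bands in the middle
third of $\mathsf R$. Lemma \ref{block} shows that the weights
\[
\mathsf w_x^{\mathsf R}=\frac1s\sum_{j\le s}\mathcal K_j\sum_{i=1,2}
\1_{x\in\mathsf R_{j,i}}\mathsf w_x^{\mathsf R_{j,i}}
\]
are admissible for $\mathsf R$. Each $x$ lies in at most one band. If
$1/p'=1/p''+a^{-1/10}$, then H\"older's inequality gives
\[
\max_x\|\mathsf w^{\mathsf R}_x\|_{L^{p'}}\le(1+1/s)(1+1/a)
\max_{j,i,x}\|\mathsf w_x^{\mathsf R_{j,i}}\|_{L^{p''}}.
\]
The longer side shrinks by a factor $3/4$ at least once in every two steps. So
along any branch of the recursion, $\sum a^{-1/10}\le Ca_0^{-1/10}\le1/4$, and the
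product of the prefactors is bounded. Hence
$\sup_{\mathsf R,x}\|\mathsf w_x^{\mathsf R}\|_{L^4}<\infty$, and $\la$ is
regular.
\end{proof}

\section{Uniqueness of bounded weak solutions to \eqref{pde}}

For $V=0$, the relation between stochastic completeness and uniqueness for
filtration equations is studied in \cite{GIMP23}. Here $\Phi$ may have flat parts
and $V$ may be unbounded, so we give a proof. It uses the duality method of
\cite{ACP82}.

\begin{proof}[\bfseries Proof of Theorem \ref{uniq}]
Let $u,v$ be two solutions, and put $y=u-v$. Write $\Phi(u)-\Phi(v)=ay$ with
$0\le a\le L$. Fix $t_0\le T$ and $\phi\in C_c^\infty(M)$ with $0\le\phi\le1$. Let
$O$ be a large, smooth, relatively compact domain. Choose smooth functions $a_n$
with $1/n\le a_n\le L+1$ and $\int_0^T\!\int_O(a-a_n)^2/a_n\to0$. This is achieved
by adding $1/n$ to a sufficiently fine mollification of $a$. Let $\varphi$ be the
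smooth solution of
\[
\partial_t\varphi+a_n\Delta_\mu\varphi=V\varphi\ \text{ in }(0,t_0)\times O,\qquad
\varphi|_{\partial O}=0,\qquad\varphi(t_0)=\phi .
\]
Then $0\le\varphi\le1$. Multiplying by $\Delta_\mu\varphi$ and using Gronwall's
inequality gives $\iint a_n(\Delta_\mu\varphi)^2\le C_O$.

Let $G_O$ solve $(1-\Delta_\mu)G_O=\phi$ in $O$ with zero boundary values. It
increases with $O$, so $\phi\le CG_O$ with $C$ independent of large $O$. Since
$\Delta_\mu G_O\le G_O$, the maximum principle gives
$\varphi\le Ce^{(L+1)(t_0-t)}G_O$. Comparing normal derivatives, we obtain
\[
-\int_O\Delta_\mu\varphi\,d\mu\le-C\int_O\Delta_\mu G_O\,d\mu
=C\Big(\int\phi\,d\mu-\int_OG_O\,d\mu\Big)=:\epsilon_O .
\]
As $O\nearrow M$, the function $G_O$ increases to the minimal resolvent of $\phi$.
By stochastic completeness its integral is $\int\phi\,d\mu$, so $\epsilon_O\to0$.

Let $\zeta$ be smooth and convex, vanishing near $0$, with $0\le\zeta'\le1$. Then
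$\zeta(\varphi)$ has compact support in $O$ and is an admissible test function.
Thus
\[
\int y_{t_0}\zeta(\phi)\,d\mu=\int_0^{t_0}\!\!\int y\Big\{\zeta'(\varphi)
(\partial_t\varphi+a\Delta_\mu\varphi)-V\zeta(\varphi)
+a\zeta''(\varphi)|\nabla\varphi|^2\Big\}\,d\mu\,dt .
\]
We have $\int\zeta''(\varphi)|\nabla\varphi|^2=-\int\zeta'(\varphi)\Delta_\mu\varphi$.
Letting $\zeta'\to1$ on $(0,\infty)$ yields
\[
\Big|\int y_{t_0}\phi\,d\mu\Big|\le\iint|a-a_n|\,|\Delta_\mu\varphi|+LT\epsilon_O .
\]
The first term tends to zero as $n\to\infty$, by Schwarz's inequality. Letting
$O\nearrow M$, we conclude that $y_{t_0}=0$.
\end{proof}

\end{document}
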